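\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{On the Reconstruction of\\ Multilinear Depth-Three Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Multilinear depth-three arithmetic circuits are shown to be learnable
from their values in randomized polynomial time, in any fixed positive
characteristic. The top fan-in is arbitrary, and no genericity is assumed.
The output is a general arithmetic circuit for the same polynomial.

The algorithm applies to every polynomial of bounded individual degree
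in $n$ variables that is a sum of $r$ products of polynomials of bounded
degree. Its cost is polynomial in $n$ and $r$, and does not depend on the
number of factors. Earlier worst-case algorithms for multilinear
depth-three circuits take polynomial time only when $r$ is constant or
grows very slowly.

The proof exhibits a family of polynomially many derivatives from which
the next derivatives can be computed by a short program. Limits of
circuits are covered as well.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}
\label{sec:intro}

A {\em depth-three circuit} is an expression of a polynomial as a sum of
products of affine forms:
\begin{equation}
\label{eq:sps}
  f(x_1,\dots,x_n)=\sum_{j=1}^{r}\prod_{\nu}\ell_{j\nu}(x_1,\dots,x_n).
\end{equation}
The number $r$ is its {\em top fan-in}. The circuit is {\em multilinear}
if the factors of each product involve disjoint sets of variables. The
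partition of the variables may change from one product to the next.

Suppose that we can evaluate $f$ at points of our choice, but cannot see
the expression~(\ref{eq:sps}). The {\em reconstruction problem} asks for a
small arithmetic circuit that computes $f$. Ordinary interpolation is too
slow, since a single product may have exponentially many monomials. See
Shpilka and Yehudayoff~\cite{SY} for a survey.

For multilinear depth-three circuits, the best worst-case bound that we
know of is due to Peleg, Shpilka and Volk~\cite{PSV}. Their running time
is a polynomial in $n$, multiplied by a tower of four exponentials in $r$.
They work in zero or large characteristic, and return a circuit of the
form~(\ref{eq:sps}). To our knowledge, it has been open over every field
whether time polynomial in both $n$ and $r$ is possible, even when an
arbitrary circuit is accepted as the answer.

\medskip
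In this paper we settle that question in every fixed positive
characteristic. The proof works for a larger class of polynomials, which
we now describe.

Let $\F$ be a field of characteristic $p>0$, let $q\ge p$ be a power of
$p$, and let $t\ge1$. A polynomial has {\em width at most $t$} if it is a
linear combination of terms $\ell_1^{e_1}\cdots\ell_t^{e_t}$. Here the
$\ell_i$ are affine forms and the $e_i$ are non-negative integers, and
both may vary from term to term. Every polynomial of degree at most $t$
has width at most $t$. Every sum of powers of affine forms has width at
most $1$.

Let $\mathcal C(n,r)$ be the set of those $f\in\F[x_1,\dots,x_n]$ that
have degree less than $q$ in each variable and can be written, over some
extension of $\F$, as
\begin{equation}
\label{eq:class}
  f=\sum_{j=1}^{r}\prod_{\nu}h_{j\nu},
  \qquad\text{each $h_{j\nu}$ of width at most $t$.}
\end{equation}
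The degree restriction concerns $f$ alone. The products may have any
number of factors and any degree.

\begin{theorem}
\label{th1}
Fix $p$, $q$ and $t$. There are a constant $C$ and a randomized algorithm
with the following property. The algorithm receives $n$, $r$, a black box
for $f\in\mathcal C(n,r)$, and access to a finite set $\Omega\subset\F$
with at least $(2nr)^C/\delta$ elements, where $0<\delta<1$. It stops
within $(2nr)^C$ steps. With probability at least $1-\delta$, its output
is a division-free arithmetic circuit that computes $f$.
\end{theorem}

A query, a field operation and a random draw from $\Omega$ each count as
one step. The queries are non-adaptive. When $\F$ is too small, we follow
the usual convention and replace it by an extension of degree
$O(\log(2nr/\delta))$, in which the black box may be queried.

Taking $q=p$ and $t=1$, we obtain multilinear depth-three circuits. The
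same choice covers all multilinear polynomials of the form~(\ref{eq:sps}),
whether or not the circuit is multilinear. Larger values of $t$ give
depth-four circuits whose bottom products have bounded degree.

\medskip
The algorithm also tolerates passage to the limit. We say that
$f\in\F[x]$ is a {\em limit of sums of $r$ products} if, for some
$g\in\F[\varepsilon][x]$, the polynomial $f+\varepsilon g$ has an
expression~(\ref{eq:class}) over $\F(\varepsilon)$.

\begin{theorem}
\label{th2}
Theorem~\ref{th1} holds for every $f$ of degree less than $q$ in each
variable that is a limit of sums of $r$ products. In particular, if $\F$
is infinite, every such $f$ has a circuit of size $(2nr)^{O(1)}$.
\end{theorem}

The analogue of Theorem~\ref{th2} in characteristic zero is false; see
Section~\ref{sec:limits}.

\medskip
The scope of these results should be made clear. The output need not have
depth three, so the summands of~(\ref{eq:sps}) are not recovered. The
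exponent $C$ is very large, and it depends on the characteristic. We prove
nothing about reconstruction in characteristic zero, or for unbounded
individual degree.

\medskip
The method is as follows. We arrange the derivatives of $f$ along generic
directions into matrices. In characteristic $p$ these matrices have small
rank, and so they are spanned by rows and columns that come early in a
natural order (Section~\ref{sec:rank}). A vanishing minor then expresses
each late derivative through earlier ones. With a suitable weight on the
derivatives, this recursion stays inside a set of polynomial size
(Section~\ref{sec:rec}). We measure the early derivatives at one random
point, and use the recursion to carry them to an arbitrary point, one
coordinate at a time (Section~\ref{sec:prob}).

\medskip
{\bf Historical remarks}. Circuits of depth two, that is, sparse
polynomials, are reconstructed by the algorithms of Ben-Or and
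Tiwari~\cite{BT} and of Klivans and Spielman~\cite{KSp}. If all products
in a multilinear depth-three circuit use the same partition of the
variables, the multiplicity automata of Beimel et al.~\cite{BBBKV} give a
polynomial-time algorithm for every $r$; see Klivans and
Shpilka~\cite{KSh}. There too the output is not of depth three: it is a
read-once oblivious branching program. Kayal, Nair and Saha~\cite{KNS}
showed that such programs may need exponential size when the partitions
differ. A circuit of least top fan-in is NP-hard to find even with a
common partition, by H{\aa}stad's theorem on tensor rank~\cite{Has}.

For differing partitions, the case $r=2$ was solved by
Shpilka~\cite{Shp}. Constant $r$ was treated by Karnin and
Shpilka~\cite{KaS} and by Bhargava, Saraf and Volkovich~\cite{BSV}; see
also the corrections in~\cite{PSV}. Large top fan-in has been reached
under non-degeneracy assumptions, by Kayal and Saha~\cite{KSa} for
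homogeneous depth-three circuits and by Garg, Kayal and Saha~\cite{GKS}
for sums of powers of low-degree polynomials. For sums of sufficiently
high powers there are recent worst-case algorithms, due to Shpilka and
Tal~\cite{ST} and to Kaplan, Shpilka and Tal~\cite{KST}.

Several known ideas enter the proof. Our matrices are a version of the
{\em affine projections of partials} of~\cite{GKS}, reduced modulo $q$-th
powers. Derivatives are reduced modulo squares in the work of Kayal,
Limaye, Saha and Srinivasan~\cite{KLSS}. Bounding a space of derivatives
by writing its elements as a fixed polynomial times a multiplier of low
degree is due to Kayal~\cite{Kay}. Logarithmic derivatives of product
gates are central in Dutta, Dwivedi and Saxena~\cite{DDS}.

Lemma~\ref{lem:moves} is a form of the Borel-fixedness of generic initial
ideals, due to Galligo and to Bayer and Stillman
(see~\cite[\S15.9]{Eis}). It is also related to Kalai's algebraic
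shifting~\cite{Kal} and to the cone-closed bases of Forbes, Ghosh and
Saxena~\cite{FGS}, who give a version of Lemma~\ref{lem:query}. Guo,
Kumar, Saptharishi and Solomon~\cite{GKSS} turn an algebraic relation
among the derivatives of a polynomial into a circuit for it, at a cost
exponential in the number of variables. For Boolean circuits, lower bound
proofs were turned into learning algorithms by Carmosino, Impagliazzo,
Kabanets and Kolokolova~\cite{CIKK}.

Only three outside results are used as such: Berkowitz's
algorithm~\cite{Ber}, Strassen's elimination of divisions~\cite{Str}, and
the Schwartz--Zippel lemma~\cite{Sch,Zip}. Each is recalled where it is
needed.

\section{Reduced Taylor Coefficients and Rank}
\label{sec:rank}

Throughout, $f\in\mathcal C(n,r)$ and logarithms are in base $2$. We fix
the integers
\begin{equation}
\label{eq:param}
  \theta=q^3t,\qquad L=\lceil\log(2nr)\rceil,\qquad
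  \rho=11\,\theta L,\qquad M=2^{L+1}\rho .
\end{equation}
Note that $\theta\ge8$ and $M\ge n$.

Let $x,v_1,\dots,v_M$ be vectors of $n$ indeterminates each, and let
$K=\F(x,v)$ be the field of rational functions in all of them. Expand
\begin{equation}
\label{eq:taylor}
  f(x+\xi_1v_1+\dots+\xi_Mv_M)=\sum_m y_m\cdot m,
\end{equation}
where $m=\xi_1^{m_1}\cdots\xi_M^{m_M}$ runs over the monomials in $\xi$.
Thus $y_m\in\F[x,v]$ is a Hasse derivative of $f$ along the directions
$v_i$. It has total degree at most $nq$, and $y_1=f(x)$. We write
$\supp m=\{i:m_i>0\}$.

\begin{definition}
A monomial $m$ is {\em reduced} if $m_i<q$ for all $i$.
\end{definition}

Two substitution rules follow from~(\ref{eq:taylor}) and the binomial
theorem. Under $x\mapsto x+\sum_i\sigma_iv_i$, we have
\begin{equation}
\label{eq:shift}
  y_m\ \longmapsto\ \sum_s\binom{ms}{s}\,y_{ms}\,\sigma^s,
  \qquad\text{where }\ \binom{ms}{s}=\prod_i\binom{m_i+s_i}{s_i}.
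\end{equation}
Here $s$ runs over the monomials in $\xi$, and
$\sigma^s=\prod_i\sigma_i^{s_i}$. Under $v_i\mapsto v_i+\sigma v_j$, with
$i\ne j$, we have
\begin{equation}
\label{eq:shear}
  y_m\ \longmapsto\ \sum_{l=0}^{m_i}\binom{m_j+l}{l}\,
  y_{m(\xi_j/\xi_i)^l}\,\sigma^l .
\end{equation}
Moreover,
\begin{equation}
\label{eq:carry}
  \binom{e+l}{l}=0\ \text{ in }\F
  \qquad\text{whenever } e<q,\ l<q\text{ and } e+l\ge q .
\end{equation}
Indeed, $(1+z)^{e+l}=(1+z^q)(1+z)^{e+l-q}$ and $e+l-q<l<q$. Suppose, then,
that $m$ is reduced and that we look only at exponents less than $q$ in
the variables $\sigma$. By~(\ref{eq:carry}), only reduced monomials appear
in~(\ref{eq:shift}) and~(\ref{eq:shear}).

\begin{definition}
Let $I$ and $J$ be disjoint subsets of $\{1,\dots,M\}$, and let $k\ge1$.
The matrix $H(I,J,k)$ has a row for each reduced monomial $a$ with
$\supp a\subset I$ and $\deg a\le qk$. It has a column for each reduced
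monomial $b$ with $\supp b\subset J$. Its entry in row $a$ and column $b$
is $y_{ab}$.
\end{definition}

The role of the characteristic can be seen in the simplest case.

\begin{example}
Let $p=q=2$, and let $g$ be a product of non-zero affine forms $\ell_\nu$.
A first derivative of $g$ is $g$ times a linear combination of the
$1/\ell_\nu$. Evaluate it at $z=x+\sum_{j\in J}\xi_jv_j$, modulo the
squares $\xi_j^2$. Then $\ell_\nu(z)^2=\ell_\nu(x)^2$, so that
\[
  \frac1{\ell_\nu(z)}=\frac{\ell_\nu(z)}{\ell_\nu(x)^2}
\]
has degree at most $1$ in $\xi$. The first derivatives of $g$ therefore
span at most $|J|+1$ dimensions over $K$, however many factors there are.
\end{example}

\begin{lemma}
\label{lem:rank}
If $f$ has an expression~(\ref{eq:class}), then
\[
  \rank_K H(I,J,k)\ \le\ r\binom{|J|+\theta k}{\theta k}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Extending $\F$ does not change the rank, so we may assume that the
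$h_{j\nu}$ have coefficients in $\F$. We may also assume that they are
non-zero. Put
\[
  A=K[\xi_j:j\in J]\big/(\xi_j^q:j\in J),
  \qquad z=x+\sum_{j\in J}\xi_jv_j\in A^n .
\]
Let $A_D\subset A$ be spanned by the monomials of degree at most $D$. If
$u\in A$ has constant term $u_0$, then $u^q=u_0^q\in K$. Row $a$ of the
matrix lists the coordinates of an element of $A$, namely the coefficient
of $a$ in $f(z+\sum_{i\in I}\xi_iv_i)$.

Let $h\ne0$ have width at most $t$, and write
\[
  h\Bigl(z+\sum_{i\in I}\xi_iv_i\Bigr)=h(z)+\sum_{\mu\ne1}c_\mu\,\mu,
  \qquad c_\mu\in A,
\]
where $\mu$ runs over monomials supported in $I$. Both $h(z)$ and the
$c_\mu$ are $K$-linear combinations of products
$\ell_1(z)^{e_1}\cdots\ell_t(z)^{e_t}$. Since $\ell_i(z)^q\in K$, they all
lie in $A_{t(q-1)}$. The constant term of $h(z)$ is $h(x)\ne0$. Hence
$h(z)$ is invertible, and
\[
  \frac{c_\mu}{h(z)}=\frac{c_\mu\,h(z)^{q-1}}{h(x)^q}\ \in\ A_{q^2t}.
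\]

Now let $g$ be a product of such polynomials $h$. The coefficient of $a$
in $g(z+\sum_{i\in I}\xi_iv_i)$ is $g(z)$ times a sum of products of at
most $\deg a\le qk$ of these quotients. It therefore belongs to
$g(z)A_{\theta k}$. Thus all rows lie in a sum of $r$ spaces, each of
dimension at most $\dim A_{\theta k}\le\binom{|J|+\theta k}{\theta k}$.
\end{proof}

\begin{remark}
\label{rem:only}
The degree of $f$ played no part in this proof. The
expression~(\ref{eq:class}) will not be used again.
\end{remark}

\medskip
We next locate bases of rows and of columns. Order the monomials by total
degree, and break ties lexicographically with
$\xi_1\prec\xi_2\prec\cdots$. This order extends to monomials with
negative exponents, and it is compatible with multiplication.

\begin{definition}
A row of $H(I,J,k)$ is {\em standard} if it is not a $K$-linear
combination of the earlier rows. Standard columns are defined in the same
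way.
\end{definition}

The standard rows form a basis of the row space, and the standard columns
form a basis of the column space. The next two lemmas are stated for rows.
They hold for columns with $J$ in place of $I$, by the same proofs.

\begin{lemma}
\label{lem:moves}
Let $m$ be a standard row, and suppose that $m_j=e\ge1$. Then $m/\xi_j^e$
is standard. So is $m(\xi_i/\xi_j)^e$, for every
$i\in I\setminus\supp m$ with $i<j$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:moves}]
Let $\pi=\xi_j$ in the first case and $\pi=\xi_j/\xi_i$ in the second.
Then $\pi\succ1$, and the row in question is $\bar m=m/\pi^e$. If it is
not standard, there are $\kappa_a\in K$ such that
\[
  y_{\bar mb}=\sum_{a\prec\bar m}\kappa_a\,y_{ab}
  \qquad\text{for every column } b .
\]
Substitute $x\mapsto x+\sigma v_j$ in the first case, and
$v_i\mapsto v_i+\sigma v_j$ in the second. Either substitution extends to
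a homomorphism $K\to K[[\sigma]]$, because it is the identity modulo
$\sigma$. Compare the coefficients of $\sigma^e$, using~(\ref{eq:shift})
or~(\ref{eq:shear}).

On the left we get $y_{mb}$, since $\xi_j$ does not occur in $\bar mb$. On
the right we get a linear combination of the $y_{a\pi^lb}$ with
$a\prec\bar m$ and $0\le l\le e$. Its coefficients do not depend on $b$,
because $I$ and $J$ are disjoint. By~(\ref{eq:carry}), only reduced
monomials $a\pi^l$ occur. They satisfy
$a\pi^l\prec\bar m\pi^l\preceq m$. In particular their degree is at most
$\deg m$, so they are rows of the matrix, and they are earlier than $m$.
This contradicts the choice of $m$.
\end{proof}

The {\em position} of an element of $I$ is its place when $I$ is listed in
increasing order, starting from $1$.

\begin{lemma}
\label{lem:light}
Suppose that $\rank H(I,J,k)\le2^\rho$. Let the support of a standard row
occupy the positions $\nu_1<\dots<\nu_d$ in $I$. Then
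\[
  d\le\rho\qquad\text{and}\qquad
  \sum_{\alpha=1}^d\log\Bigl(1+\frac{\nu_\alpha}{\rho}\Bigr)\le3\rho .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
By Lemma~\ref{lem:moves}, deleting variables produces $2^d$ different
standard rows. So $d\le\rho$.

Put $\gamma_\alpha=(\nu_\alpha-\alpha+1)/\rho$, and take a subset
$T=\{\alpha_1<\dots<\alpha_l\}$ of $\{1,\dots,d\}$. Consider the sets of
positions $\nu'_1<\dots<\nu'_l$ with $\nu'_i\le\nu_{\alpha_i}$ for all
$i$. Each of them is the support of a standard row. To see this, delete
the variables outside $T$, and then move the remaining ones to their new
positions, lowest first. At each move the target is either unoccupied or
the current position, so Lemma~\ref{lem:moves} applies.

To count these sets, choose $l$ distinct positions in turn, the $i$-th one
being at most $\nu_{\alpha_i}$. This can be done in
\[
  \prod_{i=1}^l(\nu_{\alpha_i}-i+1)\ \ge\
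  \rho^{\,l}\prod_{\alpha\in T}\gamma_\alpha
\]
ways. Sorting the chosen positions preserves the upper bounds, and each
set arises at most $l!\le\rho^{\,l}$ times. There are at most $2^\rho$
standard rows, so $\prod_{\alpha\in T}\gamma_\alpha\le2^\rho$. Finally,
since $d\le\rho$,
\[
  \prod_{\alpha=1}^d\Bigl(1+\frac{\nu_\alpha}{\rho}\Bigr)
  \le\prod_{\alpha=1}^d(2+\gamma_\alpha)
  =\sum_T2^{d-|T|}\prod_{\alpha\in T}\gamma_\alpha
  \le3^d\,2^\rho\le2^{3\rho}. \qedhere
\]
\end{proof}

\section{Recurrence Relations among the Coefficients}
\label{sec:rec}

Lemma~\ref{lem:light} tells us how monomials should be measured.

\begin{definition}
The {\em weight} of an index $i$, and that of a monomial $m$, are
\[
  w(i)=\log\Bigl(1+\frac i\rho\Bigr),\qquad
  w(m)=\sum_{i\in\supp m}w(i).
\]
\end{definition}

We have $w(mm')\le w(m)+w(m')$, with equality when the supports are
disjoint. Also $w(i)\le L+2\le\rho$ for all $i\le M$. Set
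\[
  \lambda=1870\,\theta^2,\qquad W=(\lambda2^\lambda+170\,\theta)\,\rho,
\]
and define
\[
  S=\{m\text{ reduced}:w(m)\le W\},\qquad
  U=\{m\text{ reduced}:w(m)\le W+q\rho\}.
\]
These sets are small. Indeed,
\[
  \sum_{m\text{ reduced}}4^{-w(m)}
  =\prod_{i=1}^M\Bigl(1+\frac{q-1}{(1+i/\rho)^2}\Bigr)\le\exp(q\rho),
\]
because $\sum_{i\ge1}(1+i/\rho)^{-2}\le\rho$. As $W$ and $\rho$ are
constant multiples of $L$, it follows that
\begin{equation}
\label{eq:size}
  |S|\le|U|\le4^{W+q\rho}\exp(q\rho)=(2nr)^{O(1)} .
\end{equation}
Both sets are closed under taking divisors. They can therefore be listed
in polynomial time, by adding one variable at a time. Comparing weights
amounts to comparing rational numbers.

The aim of this section is the following statement.

\begin{proposition}
\label{prop}
There is a straight-line program with divisions, of size $(2nr)^{O(1)}$,
that computes $(y_m)_{m\in U}$ from $(y_m)_{m\in S}$.
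\end{proposition}

The program will be explicit, apart from the choice of certain minors. Its
construction rests on a way of cutting a heavy monomial into a row, a
column and a remainder.

\begin{lemma}
\label{lem:split}
Let $m\in U\setminus S$. In polynomial time, and without reference to $f$,
one can find a factorization $m=abs$ with pairwise disjoint supports,
together with $I$, $J$ and $k$, such that:
\begin{enumerate}
\item $a$ is a row and $b$ is a column of $H(I,J,k)$, and $w(ab)\le W$;
\item every standard row has weight less than $w(a)$;
\item every standard column has weight less than $w(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
We make the choices first, and then check the weights.
\begin{itemize}
\item[Step 1:]
Fewer than $2^\lambda\rho$ indices have weight less than $\lambda$. So the
indices in $\supp m$ of weight at least $\lambda$ have total weight more
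than $170\,\theta\rho$. List them in decreasing order. Take the shortest
initial segment of weight more than $4\rho$, and then the shortest
following segment of weight more than $(4+165\,\theta)\rho$. Both exist,
since a single index weighs at most $\rho$ and
$10+165\,\theta\le170\,\theta$.

Let $a$ and $b$ be the parts of $m$ supported on these two segments, and
let $s=m/(ab)$. Then
\[
  4\rho<w(a)\le5\rho,\qquad w(b)>(4+165\,\theta)\rho,\qquad
  w(ab)\le170\,\theta\rho\le W .
\]
Moreover, $ab$ involves at most $170\,\theta\rho/\lambda=L$ variables.

\item[Step 2:]
Let $k=|\supp a|$ and $u=\lceil2^{L/k}\rceil$. Since $1\le k\le L$, we
have
\[
  L/k\le u\le2^L,\qquad L\le k\log u\le2L .
\]
Let $J_0$ consist of the $\rho u$ smallest indices outside $\supp a$.
These exist, as $\rho u+k\le M$. Put
\[
  J=J_0\cup\supp b,\qquad I=\{1,\dots,M\}\setminus J .
\]
Then $|J|\le\rho u+L$, and item~1 holds.

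\item[Step 3:]
We bound the rank. We have $|J|/(\theta k)\le12\,uL/k\le12u^2$. The
estimate $\binom{N}{D}\le(3N/D)^D$ gives
\[
  \binom{|J|+\theta k}{\theta k}\le(64u^2)^{\theta k}
  \le2^{6\theta L+4\theta L}.
\]
Since $r\le2^L$, Lemma~\ref{lem:rank} shows that the rank of $H(I,J,k)$ is
at most $2^{11\theta L}=2^\rho$. So Lemma~\ref{lem:light} applies to its
rows and to its columns.

\item[Step 4:]
The element of $I$ in position $\nu$ is at most
$\nu+|J|\le\nu+2\rho u$. Its weight is therefore at most
$\log(1+\nu/\rho)+\log(4u)$. A row involves at most $qk$ variables. Hence
a standard row weighs at most
\[
  3\rho+qk\log(4u)\le3\rho+4qL\le4\rho<w(a).
\]
This is item~2.

\item[Step 5:]
Consider a standard column. The first $\rho u$ positions of $J$ are
occupied by $J_0$. The element in such a position $\nu$ is at most
$\nu+k\le\nu+\rho$, so its weight is at most $1+\log(1+\nu/\rho)$. By both
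parts of Lemma~\ref{lem:light}, these positions contribute at most $4\rho$
to the weight of the column.

Each later position $\nu$ has $\log(1+\nu/\rho)\ge\log u\ge L/k$. So the
column uses at most $3\rho k/L=33\,\theta k$ of them. The elements in
these positions belong to $\supp b$. They are smaller than every element
of $\supp a$, and so each weighs at most $w(a)/k\le5\rho/k$. Altogether,
the column weighs at most $(4+165\,\theta)\rho<w(b)$. This is
item~3. \qedhere
\end{itemize}
\end{proof}

For $m\in U\setminus S$, take $a$, $b$, $s$, $I$, $J$, $k$ from
Lemma~\ref{lem:split}. Let $H_m$ be the submatrix of $H(I,J,k)$ formed by
the rows of weight less than $w(a)$ and the columns of weight less than
$w(b)$. It has at most $|S|$ rows and at most $|S|$ columns. Its entries
are among the $y_\mu$ with $\mu\in S$. It retains all standard rows and
all standard columns, and therefore
\begin{equation}
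\label{eq:samerank}
  \rank_K H_m=\rank_K H(I,J,k).
\end{equation}

\begin{definition}
A {\em pivot} for $m$ is a non-singular square submatrix of $H_m$ of the
largest possible size. Its determinant is denoted by $\Delta_m$. If $H_m$
has rank zero, the pivot is empty and $\Delta_m=1$.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{prop}]
Choose a pivot for each $m\in U\setminus S$. Border it with row $a$ and
column $b$ of $H(I,J,k)$. By~(\ref{eq:samerank}), the bordered matrix is
singular. Hence
\begin{equation}
\label{eq:minor}
  \Delta_m\,y_{ab}+\Gamma_m=0,
\end{equation}
where $\Gamma_m$ is the determinant of the bordered matrix with its corner
entry $y_{ab}$ replaced by zero. Both $\Delta_m$ and $\Gamma_m$ involve
only entries $y_\mu$ with $w(\mu)<w(ab)$.

It remains to bring in the factor $s$. Work in the algebra
\[
  B=K[\sigma_i:i\in\supp s]\big/(\sigma_i^{s_i+1}:i\in\supp s).
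\]
It has a basis indexed by the divisors of $s$, so its dimension is at most
$|U|$. Let a hat denote the substitution
$x\mapsto x+\sum_{i\in\supp s}\sigma_iv_i$, with values in $B$.
By~(\ref{eq:shift}),
\begin{equation}
\label{eq:hat}
  \hat y_\mu=\sum_{s'\mid s}\binom{\mu s'}{s'}\,y_{\mu s'}\,\sigma^{s'} .
\end{equation}
The supports of $ab$ and $s$ are disjoint, so the coefficient of
$\sigma^s$ in $\hat y_{ab}$ is exactly $y_m$. The element $\hat\Delta_m$
is invertible, since its constant term is $\Delta_m$.
Thus~(\ref{eq:minor}) yields the recurrence
\begin{equation}
\label{eq:rec}
  y_m=-\,\text{coefficient of }\sigma^s\text{ in }\
  \hat\Gamma_m\big/\hat\Delta_m .
\end{equation}
The right-hand side depends only on the $y_{\mu s'}$ that occur
in~(\ref{eq:hat}) for $w(\mu)<w(ab)$. By~(\ref{eq:carry}), we need only
those with $\mu s'$ reduced. For these,
\[
  w(\mu s')\le w(\mu)+w(s)<w(ab)+w(s)=w(m).
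\]
So we can compute the $y_m$ with $m\in U\setminus S$ in order of
increasing weight, without ever leaving $U$.

Let us bound the cost of~(\ref{eq:rec}). Berkowitz's algorithm~\cite{Ber}
computes an $N\times N$ determinant over any commutative ring with
$N^{O(1)}$ ring operations and no divisions. An operation in $B$ takes
$O(|U|^2)$ operations in $K$. Finally,
\[
  \frac1{\hat\Delta_m}=\frac1{\Delta_m}\sum_{l=0}^{\deg s}
  \Bigl(1-\frac{\hat\Delta_m}{\Delta_m}\Bigr)^l,
\]
and $\deg s<|U|$. The whole program has size $|U|^{O(1)}$, which is
polynomial by~(\ref{eq:size}).
\end{proof}

\begin{remark}
\label{rem:program}
Once we know which rows and columns form the pivots, the program can be
written down in polynomial time. Its constants lie in the prime field, and
it divides only by the $\Delta_m$.
\end{remark}

\section{The Algorithm and its Probability of Failure}
\label{sec:prob}

The pivots will be found numerically, at a single point. Draw the
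coordinates of $x^0,v_1^0,\dots,v_M^0\in\F^n$ independently and uniformly
from $\Omega$. Call the point $(x^0,v^0)$ {\em good} if
$v_1^0,\dots,v_n^0$ are linearly independent and if, for every
$m\in U\setminus S$, the matrix $H_m(x^0,v^0)$ has the same rank as $H_m$
has over $K$.

\begin{lemma}
\label{lem:good}
The probability that $(x^0,v^0)$ is not good is at most
$(n+nq|U|^2)/|\Omega|$.
\end{lemma}

\begin{lemma}
\label{lem:query}
Suppose that $|\Omega|>nq$. For each $m\in S$, the value $y_m(x^0,v^0)$
can be computed in polynomial time from at most $(nq+1)|S|$ values of $f$,
at points that do not depend on $f$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Fix a pivot for each $m$. The polynomial
\[
  \det(v_1,\dots,v_n)\prod_{m\in U\setminus S}\Delta_m
\]
is non-zero, and its degree is at most $n+nq|U|^2$. Every point at which
it does not vanish is good. By the Schwartz--Zippel
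lemma~\cite{Sch,Zip}, a non-zero polynomial of degree $D$ vanishes at our
random point with probability at most $D/|\Omega|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:query}]
We want the coefficient of $m$ in
$G(\xi)=f(x^0+\sum_{i\in\supp m}\xi_iv_i^0)$. Let $G^*$ be the homogeneous
part of $G$ of degree $\deg m$. Its value at a point $\xi$ is found by
interpolating $\tau\mapsto G(\tau\xi)$ at $nq+1$ nodes.

For each $i\in\supp m$, apply to $G^*$ the divided difference of order
$m_i$ in the variable $\xi_i$, on $m_i+1$ distinct nodes. This functional
sends $\xi_i^{m_i}$ to $1$ and all lower powers to $0$. Every monomial of
degree $\deg m$, other than $m$, has a smaller exponent than $m$ in some
variable. So the result is the coefficient of $m$. The number of values of
$G^*$ used is $\prod_i(m_i+1)$. This is the number of divisors of $m$,
which is at most $|S|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
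We describe the algorithm, and show that it succeeds whenever $(x^0,v^0)$
is good. It gives up if it meets a singular system or a division by zero.
\begin{itemize}
\item[Step 1:]
Compute $y_m(x^0,v^0)$ for all $m\in S$, by Lemma~\ref{lem:query}. No
other queries are made.

\item[Step 2:]
For each $m\in U\setminus S$, the matrix $H_m(x^0,v^0)$ is now known. Find
a largest non-singular square submatrix of it by Gaussian elimination.
Since the point is good, the same rows and columns form a pivot for $m$,
and $\Delta_m(x^0,v^0)\ne0$. Write down the program $\Pi$ of
Proposition~\ref{prop} for these pivots.

Put $Y_m(x)=y_m(x,v^0)$. By Remark~\ref{rem:program}, $\Pi$ computes
$(Y_m(z))_{m\in U}$ from $(Y_m(z))_{m\in S}$ at every point $z$, with
coordinates in any extension of $\F$, at which all the $\Delta_m(z,v^0)$
are non-zero.

\item[Step 3:]
Express the coordinate vectors as $\mathbf e_i=\sum_{l=1}^nc_{il}v_l^0$.
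By~(\ref{eq:taylor}), each $Y_m$ has degree less than $q$ in each
variable, as $f$ does. Hence~(\ref{eq:shift}), with
$\sigma_l=c_{il}\tau$, becomes
\begin{equation}
\label{eq:walk}
  Y_m(z+\tau\mathbf e_i)=\sum_{\deg s<q}\binom{ms}{s}
  \Bigl(\prod_{l=1}^nc_{il}^{\,s_l}\Bigr)\tau^{\deg s}\,Y_{ms}(z),
\end{equation}
where $s$ runs over monomials in $\xi_1,\dots,\xi_n$. Each such $s$ is
reduced and has weight at most $q\rho$. Let $m\in S$.
By~(\ref{eq:carry}), only reduced monomials $ms$ contribute, and all of
these lie in $U$.

\item[Step 4:]
Let $x_1,\dots,x_n$ be the inputs of the circuit under construction, and
put
\[
  z^{(i)}=(x_1,\dots,x_i,\,x^0_{i+1},\dots,x^0_n),\qquad0\le i\le n .
\]
The values $(Y_m(z^{(0)}))_{m\in S}$ are the constants found in Step~1.
Suppose that $(Y_m(z^{(i-1)}))_{m\in S}$ has been computed. A copy of
$\Pi$ extends this family to $U$. Then~(\ref{eq:walk}), with
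$\tau=x_i-x_i^0$, gives $(Y_m(z^{(i)}))_{m\in S}$.

The divisions are legitimate, because each $\Delta_m(z^{(i-1)},v^0)$ is a
polynomial in $x$ that does not vanish at $x=x^0$. After $n$ rounds we
have a circuit of polynomial size, with divisions, for
$Y_1(z^{(n)})=f(x)$.

\item[Step 5:]
Remove the divisions by Strassen's method~\cite{Str}. Every gate computes
a power series in $x-x^0$, and every divisor has a non-zero constant term.
Replace each gate by its homogeneous components of degrees $0,\dots,nq$.
The components of degree $0$ are elements of $\F$, which the algorithm
computes. A sum, product or quotient then takes $O(n^2q^2)$ division-free
gates. Since $\deg f\le nq$, the components of the output add up to $f$.
\end{itemize}
By~(\ref{eq:size}), all steps take time $(2nr)^{O(1)}$. Choose $C$ so that
$(2nr)^C$ exceeds both this time and $n+nq|U|^2$. Then
Lemma~\ref{lem:good} bounds the probability of failure by $\delta$.
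\end{proof}

The proof gives $C=2^{O(\theta^2)}$. No attempt has been made to optimize
this value.

\section{The Top Fan-in Revisited}
\label{sec:limits}

The circuit entered the argument only through the rank bound, and the rank
bound involves only the top fan-in and the width. Such a bound survives a
limit.

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $f+\varepsilon g$ have an expression~(\ref{eq:class}) over
$\F(\varepsilon)$. By Remark~\ref{rem:only}, Lemma~\ref{lem:rank} applies
to $f+\varepsilon g$, whatever the degree of $g$. So every minor of its
matrix $H(I,J,k)$ of size greater than $r\binom{|J|+\theta k}{\theta k}$
vanishes. These minors are polynomials in $\varepsilon$, $x$ and $v$.
Setting $\varepsilon=0$, we find that the conclusion of
Lemma~\ref{lem:rank} holds for $f$.

The rest of the proof of Theorem~\ref{th1} uses only this conclusion and
the bound on the individual degrees of $f$. If $\F$ is infinite, a set
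$\Omega$ of the required size exists, and any successful run provides the
circuit.
\end{proof}

Over $\mathbb C$ the situation is entirely different. Kumar~\cite{Kum}
proved that every homogeneous polynomial is a limit of sums of two
products of affine forms. A general multilinear form of degree
$\lfloor n/2\rfloor$ needs circuits of exponential size, by a count of
parameters. So no polynomial bound in $n$ and $r$ alone can hold there.
Dutta, Dwivedi and Saxena~\cite{DDS} obtain polynomial size when $r$ is
constant and the number of factors is counted as well.

Orzel~\cite{Orz} showed that Kumar's theorem fails in positive
characteristic. Theorem~\ref{th2} says that, in fixed characteristic, a
multilinear limit of sums of polynomially many products of affine forms
always has a circuit of polynomial size, however long the products are.

\medskip
Two cases of the reconstruction problem remain outside our method. In
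characteristic zero, the inverse of an affine form no longer has low
degree in the truncated algebra, and the proof of Lemma~\ref{lem:rank}
breaks down. For unbounded individual degree, formula~(\ref{eq:walk})
involves non-reduced monomials, for which we have no recurrence. We do not
know whether polynomial time is possible in either case.

\end{document}
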